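\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.0in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{definition}[prop]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\ori}{\operatorname{or}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\tM}{\tilde M}

\title{Minimal Entropy of Finsler Surfaces and Domain Shape Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We solve the minimal entropy problem for Finsler metrics on closed surfaces. If a Finsler metric has entropy $h$ and Busemann area $A$, then $h^2A\geq 2\pi|\chi|$. Among smooth reversible metrics, and among Hilbert metrics of convex projective surfaces, equality holds only for constant curvature. This extends Katok's theorem from 1982, and is the two dimensional case of a conjecture of Besson, Courtois and Gallot. The proof lifts the universal cover into a convex cone and uses an asymmetric metric on the lift, of the same form as the domain shape metric which Reid used to study limits of convex projective surfaces. The area of this metric turns out to bound the Euler class. We also show that the corresponding statement for Holmes--Thompson volume is false on every closed hyperbolic manifold, in every dimension. On surfaces, a Finsler metric with triangular unit balls gives an explicit counterexample.
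\end{abstract}

\section{Introduction}
A Finsler metric on a closed $n$-manifold $M$ is a continuous function $F:TM\to\RR_{\geq0}$ which is convex and positively homogeneous on each fiber, and positive off the zero section. We call $F$ \emph{reversible} if $F(-v)=F(v)$. We call it \emph{regular} if, off the zero section, it is smooth and $F^2$ has positive definite fiberwise Hessian. Let $\Gamma=\pi_1(M)$, let $d$ be the possibly asymmetric distance on the universal cover $\tM$, and fix $o\in\tM$. The entropy of $F$ is
\[h(F)=\lim_{R\to\infty}\frac1R\log\#\{\gamma\in\Gamma: d(o,\gamma o)\leq R\}.\]
If $M$ carries a hyperbolic metric, then that metric minimizes $h^n\Vol$ among Riemannian metrics. This is due to Katok \cite{Ka} for $n=2$, and to Besson, Courtois and Gallot \cite{BCG1} for $n\geq3$. The latter authors conjectured in \cite{BCG2} that the minimum does not change when Finsler metrics are allowed to compete. See \cite{BN,ABC} for discussions of this conjecture.

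Finsler metrics have two standard volumes. Write $B_x\subset T_xM$ for the unit ball, $B_x^*\subset T_x^*M$ for the dual ball, and $\kappa_n$ for the volume of the Euclidean unit ball. The Busemann volume has density $\kappa_n/|B_x|$, and the Holmes--Thompson volume $\Vol^{\HT}$ has density $|B_x^*|/\kappa_n$. The first needs an adjustment when $F$ is not reversible. Adding a small exact form to a Riemannian metric lowers its Busemann volume without changing its entropy. This operation translates the dual balls, so we center them.

\begin{definition}
Let $F$ be a Finsler metric on a surface. For $z\in B_x^*$, let $B_x^z=\{v: F(v)-z(v)\leq1\}$ be the polar of $B_x^*-z$. The Busemann area of $F$ is
\[\Area(F)=\int_M\frac{\pi}{\min_{z}|B_x^z|}\,dx.\]
\end{definition}

For reversible $F$ the minimum is at $z=0$. In that case $\Area(F)$ is the usual Busemann area, which is the two dimensional Hausdorff measure.

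\begin{theorem}\label{main}
Every Finsler metric $F$ on a closed surface $M$ with $\chi(M)<0$ satisfies
\[h(F)^2\Area(F)\geq 2\pi|\chi(M)|.\]
\end{theorem}

\begin{theorem}\label{rigid}
Suppose that $F$ is regular and reversible, or that $F$ is the Hilbert metric of a convex projective structure on $M$. Then equality holds in Theorem \ref{main} if and only if $F$ is a Riemannian metric of constant curvature.
\end{theorem}

Katok's proof puts the metric in a conformal class, and a Finsler metric does not have one. We use instead a calibration argument, which can be phrased in terms of the domain shape metric introduced by Danciger and Stecker and developed by Reid \cite{Re}. A hypersurface in a convex cone carries an asymmetric Finsler metric whose unit balls are the sections of the cone by the tangent planes. We map $\tM$ equivariantly into the cone of positive functions on $\Gamma$. The domain shape metric of any such map has Busemann area at least $2\pi|\chi(M)|$. For well chosen maps it is bounded by $h(F)F$, up to an exact form and an arbitrarily small error. These two facts give Theorem \ref{main}.

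For the other volume, the conjectured inequality fails, even locally.

\begin{theorem}\label{saddle}
Let $(M,g)$ be a closed hyperbolic manifold of dimension $n\geq2$. There are regular reversible Finsler metrics $F$, arbitrarily $C^\infty$ close to $g$, such that
\[h(F)^n\Vol^{\HT}(F)<(n-1)^n\Vol(g).\]
\end{theorem}

\subsection{What Theorem \ref{main} says about Holmes--Thompson area}
Mahler's inequalities in the plane \cite[Section 10.7]{Sch} say that $|B_x^*||B_x^z|\geq27/4$, and that $|B_x^*||B_x|\geq 8$ if $B_x$ is symmetric. Theorem \ref{main} therefore gives
\[h(F)^2\Area^{\HT}(F)\geq\frac{27}{2\pi}|\chi(M)|\]
for all $F$, and the constant improves to $16/\pi$ for reversible $F$. In Section \ref{triangle} we find an upper bound using one of the metrics with triangular unit balls from \cite{Re}. For orientable $M$, the two bounds are
\[4.29<\frac{27}{2\pi}\leq\inf_F\frac{h(F)^2\Area^{\HT}(F)}{|\chi(M)|}\leq\frac{18}{\pi}\Big(\log\frac{3+\sqrt5}{2}\Big)^2<5.31.\]
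The Riemannian infimum is $2\pi\approx6.28$.

\subsection{Relation to other work, and future directions}
Verovic \cite{Ve} showed that hyperbolic metrics are critical points of the normalized entropy among Finsler metrics, and that locally symmetric metrics of higher rank are not minimizers. Boland and Newberger \cite{BN} adapted the barycenter method to Finsler metrics of negative flag curvature in dimension $n\geq3$. Their inequality loses a factor which measures how far the unit balls are from round. Adeboye, Bray and Constantine \cite{ABC} did the same for Hilbert metrics, and conjectured that the factor can be removed. Abbondandolo, Alves, Sa\u{g}lam and Schlenk \cite{AASS} proved lower bounds for the Holmes--Thompson normalization which lose a constant depending on the dimension. For reversible metrics on surfaces, replacing each unit ball by its John ellipse and applying Katok's theorem gives Theorem \ref{main} with a loss of $\pi/4$. To my knowledge the sharp inequality is new.

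Several ingredients of the proof are borrowed. The weights in Section \ref{shape} are Patterson's. The form $\omega$ in Section \ref{euler} is a discrete version of the form with which Besson, Courtois and Gallot calibrate surfaces in a Hilbert sphere \cite{BCG1}. Burago and Ivanov \cite{BI} used area forms of polygons to calibrate Busemann area in normed spaces. The new step is to compare $\omega$ with the domain shape ball, instead of with a Hilbert norm. Theorem \ref{saddle} is a second variation computation in the spirit of Flaminio \cite{Fl}.

The Busemann case of the conjecture in dimensions $n\geq3$ is not settled here. Two questions about surfaces also remain: the exact value of the infimum above, and whether equality can hold in Theorem \ref{main} for a reversible metric which is continuous but not Riemannian.

\subsection{Structure of the paper}
Section \ref{shape} defines the domain shape metrics we need and compares them with $F$. Section \ref{euler} expresses the Euler characteristic as the integral of a $2$-form. Section \ref{bound} bounds this form and proves Theorem \ref{main}. Section \ref{equality} proves Theorem \ref{rigid}, and Section \ref{ht} proves Theorem \ref{saddle}. Section \ref{triangle} works out an example coming from a triangle reflection group.

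\section{Domain shape metrics in a simplex}\label{shape}
Through Section \ref{equality}, $M$ is a closed surface with $\chi(M)<0$. Passing to a double cover, we assume that it is oriented.

Let $S$ be a hypersurface in a convex cone $C$. The unit ball of the domain shape metric at $p\in S$ is $\{v\in T_pS: p-v\in C\}$, see \cite[Section 2]{Re}. We take $C$ to be the nonnegative cone of $\ell^1(\Gamma)$ and $S$ to be the simplex of probability vectors, and we pull the metric back to $\tM$.

\begin{definition}
A weight map is a family of functions $p_\gamma:\tM\to[0,1]$, indexed by $\gamma\in\Gamma$, such that
\begin{itemize}
\item $\sum_\gamma p_\gamma=1$,
\item $p_{\alpha\gamma}(\alpha x)=p_\gamma(x)$ for all $\alpha\in\Gamma$,
\item on each compact set, the Lipschitz constants of the $p_\gamma$ have finite sum.
\end{itemize}
Its domain shape ball, defined at almost every $x$, is
\[D_x=\{v\in T_x\tM: dp_\gamma(v)\leq p_\gamma(x)\text{ for all }\gamma\}.\]
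\end{definition}

The set $D_x$ is convex, possibly unbounded, and depends equivariantly on $x$.

Now let $F$ be a Finsler metric, with entropy $h$. For $s>h$, put
\[f_\gamma(x)=d(x,\gamma o),\qquad W(x)=\sum_\gamma e^{-sf_\gamma(x)},\qquad p_\gamma=\frac{e^{-sf_\gamma}}{W}.\]
The series converges locally uniformly and the $f_\gamma$ are uniformly Lipschitz, so $p$ is a weight map. At almost every point all the $f_\gamma$ are differentiable. There we set
\[\lambda_\gamma=-df_\gamma,\qquad z=\sum_\gamma p_\gamma\lambda_\gamma.\]
Then
\begin{equation}\label{dp}
d\log W=sz,\qquad dp_\gamma=s\,p_\gamma(\lambda_\gamma-z).
\end{equation}

\begin{lemma}\label{compare}
At almost every $x$ we have $z\in B_x^*$ and $D_x\supset s^{-1}B_x^z$.
\end{lemma}
\begin{proof}
The inequality $f_\gamma(x)\leq d(x,y)+f_\gamma(y)$ gives $\lambda_\gamma\leq F$. So each $\lambda_\gamma$ lies in $B_x^*$, and so does their average $z$. By (\ref{dp}), $dp_\gamma(v)\leq s\,p_\gamma\,(F(v)-z(v))$.
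\end{proof}

In polar coordinates, $|B_x^z|=\frac12\int(F(u)-z(u))^{-2}du$. This function of $z\in B_x^*$ is lower semicontinuous, infinite on the boundary, and strictly convex in the interior. It thus has a unique minimum, which is at $z=0$ when $F$ is reversible.

\section{Review of the Euler class}\label{euler}
Choose an auxiliary hyperbolic metric, so that $\tM=\HH^2$. Choose $\xi\in\partial\HH^2$ with trivial stabilizer in $\Gamma$. For $a,b,c\in\Gamma$, let $\ori(a,b,c)=\pm1$ be the cyclic orientation of $(a\xi,b\xi,c\xi)$, and let it be $0$ if two of the points agree. To a weight map we associate the $\Gamma$-invariant $2$-form
\[\omega=\sum_{a,b,c}\ori(a,b,c)\,p_a\,dp_b\wedge dp_c.\]
The sum converges absolutely in $L^\infty_{\mathrm{loc}}$.

Cutting the circle at a point gives a linear order on $\Gamma$. Let $\sgn(a,b)$ be $1$, $0$, or $-1$ according as $a<b$, $a=b$, or $a>b$. Then $\ori(a,b,c)=\sgn(a,b)+\sgn(b,c)+\sgn(c,a)$. Since $\sum p_a=1$ and $\sum dp_a=0$, we get
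\begin{equation}\label{polygon}
\omega=2\sum_{b<c}dp_b\wedge dp_c.
\end{equation}
So $\omega$ is four times the signed area of the closed polygon in $T_x^*\tM$ whose edges, in order, are the covectors $dp_\gamma$.

\begin{lemma}\label{class}
For every weight map, $\int_M\omega=2|\chi(M)|$.
\end{lemma}
\begin{proof}
Let $p^0$ and $p^1$ be weight maps. Apply the definition of $\omega$ to $p^t=(1-t)p^0+tp^1$, viewed as a family of functions on $\tM\times(0,1)$. This gives a $\Gamma$-invariant form, which still satisfies (\ref{polygon}). It is closed in the sense of distributions, because the $p^t_\gamma$ are Lipschitz. By Stokes' theorem, the integral over $M\times\{t\}$ has distributional derivative zero in $t$. That integral is a polynomial in $t$, so it is constant. It therefore suffices to treat one weight map.

Take a geodesic triangulation of $M$ with a single vertex, the image of $o$. Lift it to $\HH^2$, and let $p_\gamma$ be the barycentric coordinate of the vertex $\gamma o$. On a positively oriented triangle $(ao,bo,co)$ we have $\omega=2\ori(a,b,c)\,dp_b\wedge dp_c$, which integrates to $\ori(a,b,c)$. So $\pi\int_M\omega$ is the sum, over the triangles of $M$, of the signed areas of the ideal triangles $(a\xi,b\xi,c\xi)$.

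For $y\in\HH^2$, the geodesic triangles $(ay,by,cy)$ define a map $M\to M$ homotopic to the identity. Their signed areas therefore add up to $2\pi|\chi(M)|$. Letting $y$ tend to $\xi$ finishes the proof.
\end{proof}

\section{Domain shape area bounds the Euler class}\label{bound}
We use Wulff's isoperimetric inequality, a consequence of the Brunn--Minkowski inequality \cite{Ga}. For a planar convex body $K$, write $H_K$ for its support function. Wulff's inequality says that a simple polygon $U$, with side lengths $l_i$ and outer unit normals $n_i$, satisfies $\big(\sum l_iH_K(n_i)\big)^2\geq4|K||U|$. We need a version for polygons which cross themselves.

\begin{lemma}\label{wulff}
Let $K$ be a convex body in a plane with area form $\alpha$. Let $(e_i)$ be a countable, linearly ordered, absolutely summable family of covectors with $\sum e_i=0$. Then
\[\Big|\frac{2\sum_{i<j}e_i\wedge e_j}{\alpha}\Big|\leq\frac{\big(\sum_iH_K(e_i)\big)^2}{|K|}.\]
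\end{lemma}
\begin{proof}
Keep finitely many of the $e_i$ and add a final edge to close the polygon. This extra edge tends to zero as more edges are kept, so we may assume the family is finite. By continuity, we may also assume that the polygon is in general position.

The left side is four times the absolute value of the signed area. Call $\sum H_K(e_i)$ the length of the polygon. If the polygon is simple, the claim is Wulff's inequality for $K$ or for $-K$, depending on the orientation. Otherwise, cut it at its crossings into simple closed polygons. Signed areas add and lengths add. Since the lengths $L_k$ of the pieces are nonnegative, $\sum L_k^2\leq(\sum L_k)^2$.
\end{proof}

\begin{prop}\label{dsarea}
For every weight map, $|\omega|\leq dx/|D_x|$ almost everywhere. Consequently
\[\int_M\frac{\pi}{|D_x|}\,dx\geq2\pi|\chi(M)|.\]
\end{prop}
\begin{proof}
If $|D_x|=0$ there is nothing to prove. If $K\subset D_x$ is a convex body, then $H_K(dp_\gamma)\leq p_\gamma$, so $0\leq\sum H_K(dp_\gamma)\leq1$. Equation (\ref{polygon}) and Lemma \ref{wulff} give $|\omega|\leq dx/|K|$. Exhaust $D_x$ by such bodies, then integrate using Lemma \ref{class}.
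\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $s>h(F)$, and let $p$ be the weight map built from $F$ and $s$. Proposition \ref{dsarea} and Lemma \ref{compare} give
\begin{equation}\label{chain}
\omega\leq\frac{dx}{|D_x|}\leq\frac{s^2\,dx}{|B_x^{z(x)}|}\leq\frac{s^2\,dx}{\min_z|B_x^z|}.
\end{equation}
Integrating, $2\pi|\chi(M)|\leq s^2\Area(F)$. Now let $s$ decrease to $h(F)$. \qed

\section{The case of equality}\label{equality}
Metrics of constant curvature give equality by Gauss--Bonnet. For the converse, let $F$ be as in Theorem \ref{rigid}, and suppose that equality holds. In particular $h=h(F)>0$.

In the Hilbert case, the convex domain is strictly convex with $C^1$ boundary \cite{Be}. So in both cases the unit circles $S_x=\partial B_x$ are symmetric, $C^1$ and strictly convex. Also, in both cases, minimizing curves are trajectories of a $C^1$ geodesic flow. Write $c_v$ for the geodesic with initial vector $v$. For $v\in S_x$, let $L(v)$ be the unique element of $B_x^*$ with $L(v)(v)=1$.

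Let $A$ be the Busemann area form, so that $B_x$ has area $\pi$. Let $\sigma_x$ be the probability measure on $S_x$ which gives each arc the normalized area of the sector it spans. Parametrize $S_x$ counterclockwise by $\sigma_x$, and let a prime denote the derivative in this parameter. Then $A(v,v')=2\pi$, and
\begin{equation}\label{legendre}
L(v)(w)=\frac{A(w,v')}{2\pi},\qquad \int_{v}^{-v}L(u)(w)\,d\sigma_x(u)=\frac{A(v,w)}{\pi}.
\end{equation}
The first identity is checked on $w=v$ and $w=v'$. The second is its integral over the counterclockwise arc from $v$ to $-v$.

\subsection{Directions to orbit points equidistribute}
Choose $s_j\searrow h$, and let $p^j,W_j,z_j,\omega_j$ be the corresponding objects. Suppose $f_\gamma$ is differentiable at $x\neq\gamma o$. Then $\lambda_\gamma=L(v_\gamma(x))$, where $v_\gamma(x)\in S_x$ is the initial vector of the minimizing geodesic from $x$ to $\gamma o$. Put
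\[\nu_{j,x}=\sum_\gamma p^j_\gamma(x)\,\delta_{v_\gamma(x)}.\]

\begin{lemma}\label{equi}
After passing to a subsequence, $z_j(x)\to0$ and $\nu_{j,x}\to\sigma_x$ for almost every $x$.
\end{lemma}
\begin{proof}
The difference between the two ends of (\ref{chain}) is nonnegative, and its integral tends to zero. After passing to a subsequence, $\omega_j\to h^2dx/|B_x|$ almost everywhere. Fix a point $x$ where this holds. By (\ref{chain}), $|B_x^{z_j}|\to|B_x|$, so $z_j\to0$.

Let $\nu$ be a weak limit of the $\nu_{j,x}$. Apply Lemma \ref{wulff} to the covectors $dp^j_\gamma$ given by (\ref{dp}), and pass to the limit. For every convex body $K\subset T_x\tM$, this gives
\[\int H_K(L(v))\,d\nu(v)\geq\sqrt{|K|/|B_x|}.\]
Given a continuous function $\psi$ on $S_x$, take
\[K_t=\{w: L(v)(w)\leq1+t\psi(v)\text{ for all }v\in S_x\}.\]
Then $H_{K_t}(L(v))\leq1+t\psi(v)$. Aleksandrov's variational lemma \cite[Lemma 7.5.3]{Sch} says that $|K_t|=|B_x|\big(1+2t\int\psi\,d\sigma_x\big)+o(t)$. Thus $t\int\psi\,d\nu\geq t\int\psi\,d\sigma_x+o(t)$ for both signs of $t$, and so $\nu=\sigma_x$.
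\end{proof}

We record two consequences. First, $\sigma_x$ has no atoms, so $p^j_\gamma\to0$ for each fixed $\gamma$. This holds at every point, because the ratios $p_\gamma^j(x)/p_\gamma^j(y)$ are bounded for fixed $x$ and $y$. Finitely many terms can therefore be dropped from any sum below. Second, $d\log W_j=s_jz_j$ is bounded and tends to zero almost everywhere, so $W_j(x)/W_j(y)\to1$. Hence
\begin{equation}\label{ratio}
\frac{p^j_\gamma(x)}{p^j_\gamma(y)}\longrightarrow e^{-h(f_\gamma(x)-f_\gamma(y))}\qquad\text{as }j\to\infty,\text{ uniformly in }\gamma.
\end{equation}

\begin{lemma}\label{minimize}
All geodesics in $\tM$ are minimizing. On each compact set, the fields $v_\gamma$ are equicontinuous once finitely many $\gamma$ are discarded. Moreover $\nu_{j,x}\to\sigma_x$ for every $x$.
\end{lemma}
\begin{proof}
Let $x$ be as in Lemma \ref{equi}. Since $\sigma_x$ has full support, each $v\in S_x$ is a limit of vectors $v_{\gamma_k}(x)$ with $\gamma_k\to\infty$. So the ray with initial vector $v$ is minimizing. This is a closed condition and such $x$ are dense, which proves the first claim. It follows that two points are joined by a unique geodesic, and that $f_\gamma$ is $C^1$ away from $\gamma o$.

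Suppose that $x_k,y_k\to x$ and $\gamma_k\to\infty$, and that $v_k=v_{\gamma_k}(x_k)\to v$ and $w_k=v_{\gamma_k}(y_k)\to w$. Since geodesics minimize,
\[f_{\gamma_k}(c_{v_k}(-1))-f_{\gamma_k}(c_{w_k}(1))=2+f_{\gamma_k}(x_k)-f_{\gamma_k}(y_k)\longrightarrow 2.\]
So $d(c_v(-1),c_w(1))\geq2$. The broken geodesic through $x$ is then minimizing, which forces $v=w$. This proves equicontinuity. Together with (\ref{ratio}) and the continuity of $\sigma_x$ in $x$, it extends Lemma \ref{equi} to every $x$.
\end{proof}

\subsection{The Jacobi equation}
Fix $x_0\in\tM$ and $v_0\in S_{x_0}$. Let $v_\epsilon$ be obtained by moving $v_0$ counterclockwise through an arc of measure $\epsilon$. Put $c_\epsilon=c_{v_\epsilon}$ and $J(t)=\partial_\epsilon c_\epsilon(t)|_{\epsilon=0}$.

\begin{lemma}\label{jacobi}
For all $t\in\RR$, we have $A(\dot c_0(t),J(t))=\dfrac{2\pi}{h}\sinh(ht)$.
\end{lemma}
\begin{proof}
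Let $\Lambda_\epsilon$ be the set of $\gamma$ such that $\gamma o$ lies strictly to the left of the line $c_\epsilon$. Put $m_j^\epsilon=\sum_{\gamma\in\Lambda_\epsilon}p^j_\gamma$, and write $x=c_0(t)$ and $x_\epsilon=c_\epsilon(t)$. We compute $m_j^0(x)-m_j^\epsilon(x)$ in two ways. The symbol $\approx$ will mean that the $\limsup$ as $j\to\infty$ of the absolute difference is $o(\epsilon)$.

By Lemma \ref{minimize}, $\gamma\in\Lambda_\epsilon$ exactly when $v_\gamma(x_\epsilon)$ lies in the open arc from $\dot c_\epsilon(t)$ to $-\dot c_\epsilon(t)$. This arc has measure $1/2$. So $m_j^\epsilon(x_\epsilon)$ and $m_j^0(x)$ both tend to $1/2$. By equicontinuity,
\[f_\gamma(x)-f_\gamma(x_\epsilon)=\epsilon L(v_\gamma(x_\epsilon))(J(t))+o(\epsilon),\]
uniformly for $\gamma$ outside a finite set. Here we use a chart to identify nearby tangent spaces. Now (\ref{ratio}) and (\ref{legendre}) give
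\[m_j^0(x)-m_j^\epsilon(x)\approx m_j^\epsilon(x_\epsilon)-m_j^\epsilon(x)\approx\frac{\epsilon h}{\pi}A(\dot c_0(t),J(t)).\]

On the other hand, $\Lambda_0\setminus\Lambda_\epsilon$ consists of those $\gamma$ with $v_\gamma(x_0)$ between $v_0$ and $v_\epsilon$. Its weight at $x_0$ tends to $\epsilon$. For all but finitely many such $\gamma$, the point $c_{v_\gamma(x_0)}(t)$ is within $o(1)$ of $x$, and $f_\gamma$ takes the value $f_\gamma(x_0)-t$ there. By (\ref{ratio}), the weight of $\Lambda_0\setminus\Lambda_\epsilon$ at $x$ is $\approx\epsilon e^{ht}$. In the same way, $\Lambda_\epsilon\setminus\Lambda_0$ corresponds to the opposite arc, and has weight $\approx\epsilon e^{-ht}$ at $x$. Therefore
\[m_j^0(x)-m_j^\epsilon(x)\approx2\epsilon\sinh(ht).\]
Comparing the two expressions proves the lemma.
\end{proof}

\subsection{End of proof of Theorem \ref{rigid}}
\emph{Regular metrics.} Let $\Pi:SM\to M$ be the unit circle bundle. Let $X$ generate the geodesic flow $\phi_t$, and let $V$ be the vertical field $v\mapsto v'$. Define $1$-forms on $SM$ by
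\[q_v=A(v,d\Pi\,\cdot),\qquad r=\mathcal L_Xq,\qquad \eta_v=L(v)\circ d\Pi.\]
We have $q(X)=r(X)=q(V)=0$. Lemma \ref{jacobi} says that $q(d\phi_tV)=\frac{2\pi}{h}\sinh(ht)$. So $r(V)=2\pi$, and $\mathcal L_X^2q-h^2q$ vanishes on $d\phi_tV$ for all $t$. It also vanishes on $X$. At each point, $X$, $V$ and $d\phi_1V$ form a basis, because $q$ vanishes on the first two and not on the third. Hence
\[\mathcal L_Xq=r,\qquad\mathcal L_Xr=h^2q.\]

The forms $q$ and $r$ are a basis for the annihilator of $X$. The Hilbert form $\eta$ satisfies $\iota_Xd\eta=0$, so $d\eta=a\,q\wedge r$ for a smooth function $a$. Both $d\eta$ and $q\wedge r$ are flow invariant, so $Xa=0$. We can thus write
\[da=a_+(r+hq)+a_-(r-hq).\]
Since $\mathcal L_Xda=0$, we get $Xa_\pm=\mp ha_\pm$. The functions $a_\pm$ are bounded, so they vanish, and $a$ is constant.

Because $\eta(V)=0$, we have $\mathcal L_V\eta=\iota_Vd\eta=-2\pi aq$. By (\ref{legendre}) this reads
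\[v''=4\pi^2a\,v.\]
A nonconstant periodic solution of this equation which bounds a convex body is an ellipse centered at the origin. So $F$ is Riemannian and $A$ is its area form. Then $A(\dot c_0,J)$ is the normal component of a Jacobi field, and Lemma \ref{jacobi} shows that the curvature is $-h^2$.

\medskip
\emph{Hilbert metrics.} Choose an affine chart in which some geodesic is $c(t)=(\tanh t,0)$. Apply Lemma \ref{jacobi} with base point $c(t_0)$. Geodesics are straight lines, so the component of $J(t)$ transverse to $c$ is a multiple of
\[\tanh t-\tanh t_0=\frac{\sinh(t-t_0)}{\cosh t\,\cosh t_0}.\]
It follows that $\sinh(h(t-t_0))/\sinh(t-t_0)$ is the product of a positive function of $t$ and a positive function of $t_0$. So $\log(\sinh(hu)/\sinh u)$ is an affine function of $u$. It is also even, hence constant, and this forces $h=1$. By Crampon's theorem \cite{Cr}, the Hilbert metric of a closed strictly convex projective surface has entropy $1$ only when the domain is an ellipse. \qed

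\section{Hyperbolic metrics do not minimize for Holmes--Thompson volume}\label{ht}
Let $(M,g)$ be a closed hyperbolic $n$-manifold. Let $m$ be the Liouville probability measure on the unit tangent bundle $SM$, let $X$ generate the geodesic flow, and let $\|\cdot\|$ be the $L^2(m)$ norm. For a smooth function $\varphi$ on $SM$, let $\nabla^h\varphi$ and $\nabla^v\varphi$ be the components of its horizontal and vertical gradients normal to the direction of the flow. Put
\[E\varphi=\nabla^h\varphi-X\nabla^v\varphi,\]
where $X$ acts by covariant differentiation. If $\varphi$ is even and $\epsilon$ is small, then
\[F_\epsilon(v)=|v|\,\big(1+\epsilon\varphi(v/|v|)\big)\]
is a regular reversible Finsler metric. Let $h_\epsilon$ be the topological entropy of its geodesic flow. We have $h_0=n-1$. Manning's inequality, which holds for Finsler metrics \cite{AASS}, gives $h(F_\epsilon)\leq h_\epsilon$. So it suffices to find $\varphi$ for which
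\[\Phi(\epsilon)=n\log h_\epsilon+\log\Vol^{\HT}(F_\epsilon)\]
has a strict local maximum at $0$.

\subsection{The second variation}
\begin{lemma}\label{second}
We have $\Phi'(0)=0$ and
\[\Phi''(0)\leq n\big(\|E\varphi\|^2-\|\nabla^v\varphi\|^2\big)+C\|\varphi\|_{C^{1/2}}^2,\]
where $C$ depends only on $(M,g)$.
\end{lemma}
\begin{proof}
In this proof, primes denote derivatives at $\epsilon=0$, and $\bar\varphi=\int\varphi\,dm$. A convex body with support function $u$ has volume $\frac1n\int u\det(u\,\mathrm{Id}+\nabla^2u)$. Expanding with $u=1+\epsilon\varphi$ in each fiber gives
\begin{equation}\label{volvar}
(\log\Vol^{\HT})'=n\bar\varphi,\qquad(\log\Vol^{\HT})''=n(n-1)\|\varphi\|^2-n\|\nabla^v\varphi\|^2-n^2\bar\varphi^2.
\end{equation}

By structural stability \cite{LMM,KKPW}, the geodesic flow of $F_\epsilon$ is conjugate to a reparametrization of the flow of $g$ by a H\"older function $\rho_\epsilon$, with $\rho_0=1$. This function depends smoothly on $\epsilon$ in a H\"older norm. Its integral over a closed $g$-geodesic $c$ is the length $\ell_\epsilon$ of the corresponding closed $F_\epsilon$-geodesic $c_\epsilon$. Since $\ell'=\int_c\varphi$, Liv\v{s}ic's theorem shows that $\rho'$ is cohomologous to $\varphi$.

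Let $Y$ be the normal component of $c'$. Linearizing the geodesic equation gives $\ddot Y-Y=E\varphi$ along $c$. Differentiating the first variation of length once more gives
\[\ell''=\int_c\langle E\varphi,Y\rangle=-\int_c\big(|\dot Y|^2+|Y|^2\big).\]
By Cauchy--Schwarz, $\int_c|Y|^2\leq\int_c|E\varphi|^2$, and then $\ell''\geq-\int_c|E\varphi|^2$. Measures carried by closed orbits are dense among invariant measures \cite{Si}, so
\[\int\rho''\,dm\geq-\|E\varphi\|^2.\]

The entropy is determined by the equation $P(-h_\epsilon\rho_\epsilon)=0$, where $P$ is the pressure. At a constant function, the first derivative of $P$ is the mean with respect to $m$, and the second is the asymptotic variance $\Var$ \cite{PP}. Differentiating twice gives
\begin{equation}\label{entvar}
(\log h)'=-\bar\varphi,\qquad(\log h)''=\bar\varphi^2-\int\rho''\,dm+(n-1)\Var(\varphi).
\end{equation}
The variance is the time integral of the autocorrelation of $\varphi$. Exponential mixing for H\"older functions \cite{Li} bounds it by a constant times $\|\varphi\|^2_{C^{1/2}}$. Combining (\ref{volvar}) and (\ref{entvar}) proves the lemma.
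\end{proof}

\subsection{End of proof of Theorem \ref{saddle}}
We make $\varphi$ oscillate rapidly across a thin tube of geodesics. Choose a cutoff function $\beta$, compactly supported in an interval $(-T,T)$, such that
\begin{equation}\label{cutoff}
\int\frac{\dot\beta^2}{\cosh^2t}\,dt<\frac12\int\frac{\beta^2}{\cosh^2t}\,dt.
\end{equation}
For large $T$ this holds if $\beta=1$ on $[-T+1,T-1]$ and $|\dot\beta|\leq2$. Choose a geodesic $c$ which is not closed, and a small disk $D\subset SM$ through $\dot c(0)$, transverse to the flow. Flowing $D$ for times $|t|<T$ sweeps out a flow box $U\cong(-T,T)\times D$. If $D$ is small, then $U$ is embedded and disjoint from $-U$.

Let $\psi$ be a smooth function on $U$ with $X\psi=0$, such that at $\dot c(0)$ we have $\nabla^h\psi=0$ and $|\nabla^v\psi|=1$. Put $Z=\nabla^v\psi$, and use dots for the action of $X$. For each normal Jacobi field $Y$, the quantity $\langle\nabla^h\psi,Y\rangle+\langle Z,\dot Y\rangle$ is constant along the flow. Since $\ddot Y=Y$, this gives
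\[\nabla^h\psi=-\dot Z,\qquad\ddot Z=Z.\]
Along $c$ we thus have $Z=(\cosh t)\,e$, where $e$ is a parallel unit field.

Let $b$ be a bump function on $D$, and put $a=b\,\beta(t)/\cosh^2t$. Define $\varphi_k=a\cos(k\psi)$ on $U$. Extend it evenly to $-U$, and by zero elsewhere. On $U$, as $k\to\infty$,
\[\nabla^v\varphi_k=-k\,aZ\sin(k\psi)+O(1),\qquad E\varphi_k=k\,(\dot aZ+2a\dot Z)\sin(k\psi)+O(1).\]
Along $c$,
\[|aZ|=\frac{|b\beta|}{\cosh t},\qquad|\dot aZ+2a\dot Z|=\frac{|b\dot\beta|}{\cosh t}.\]
Suppose $b$ is supported close enough to $\dot c(0)$. By (\ref{cutoff}) and continuity, we then have
\[\int|\dot aZ+2a\dot Z|^2dt\leq\frac12\int|aZ|^2dt\]
on every flow line of $U$, and $d\psi\neq0$ on the support of $a$. The measure $m$ is a product on $U$, and $\sin^2(k\psi)$ tends weakly to $1/2$ on the support of $a$. So there is $\delta>0$ such that
\[\|E\varphi_k\|^2-\|\nabla^v\varphi_k\|^2\leq-\delta k^2\]
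for all large $k$. Meanwhile $\|\varphi_k\|^2_{C^{1/2}}=O(k)$. For a fixed large $k$, Lemma \ref{second} gives $\Phi''(0)<0$. The metrics $F_\epsilon$ with small $\epsilon\neq0$ prove the theorem. \qed

\section{Application to a triangle reflection group}\label{triangle}
A holomorphic cubic differential $\mu$ defines a Finsler metric $F^\Delta_\mu$, the maximum of twice the real parts of the cube roots of $\mu$. Its unit balls are triangles, and it degenerates at the zeros of $\mu$. Reid \cite{Re} proved that these metrics are rescaled limits of domain shape metrics of convex projective surfaces. We compute with his example for the $(4,4,4)$ reflection group.

Take the $(4,4,4)$ tiling of the hyperbolic plane, and make each tile a Euclidean equilateral triangle. Color the vertices by $\mathbb Z/3$, so that each tile has all three colors. Direct each edge so that it raises the color by $1$. On each tile, the unit ball of $F^\Delta_\mu$ is the convex hull of the three directed edge vectors.

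The $(4,4,4)$ rotation group maps onto the quaternion group of order $8$, with torsion-free kernel, by sending its generators to $i$, $j$ and $-k$. The kernel uniformizes a surface of genus two. Passing to covers, this structure descends to every closed orientable surface $M$ of genus at least two.

Every vertex has degree $8$, so $M$ has $8|\chi(M)|$ tiles. The unit ball has three times the area of a tile. Its center is the origin, and the product of its area with that of its dual is $27/4$. Each tile therefore has Busemann area $\pi/3$ and Holmes--Thompson area $9/(4\pi)$. In total,
\[\Area(F^\Delta_\mu)=\frac{8\pi}{3}|\chi(M)|,\qquad\Area^{\HT}(F^\Delta_\mu)=\frac{18}{\pi}|\chi(M)|.\]

\begin{lemma}
The entropy of $F^\Delta_\mu$ is at most $\log\frac{3+\sqrt5}{2}$.
\end{lemma}
\begin{proof}
Label each vertex by the length of the shortest directed edge path to it from a base vertex. Along a directed edge, the label changes by an integer which is at most $1$ and congruent to $1$ modulo $3$. So the changes around a tile are $1,1,-2$, and the labels of the tile are $k,k+1,k+2$ for some $k$. Extend the label affinely to each tile. Its differential lies in the dual unit ball, so the label of a vertex is at most its $F^\Delta_\mu$ distance from the base vertex. It thus suffices to bound the growth rate $\tau$ of the number $N_k$ of vertices with label $k$.

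Let $V(t)=\sum N_kt^k$, and let $T(t)$ count tiles by their smallest label. Counting corners gives $8V=(1+t+t^2)T$. Counted by largest label, the edges have generating function $\frac12(t+2t^2)T$, and the tiles have generating function $t^2T$.

Let $\Delta_k$ be the subcomplex spanned by the vertices with label at most $k$. It is finite, connected and planar, so $\chi(\Delta_k)\leq1$. For $0<t<1/\tau$ we get
\[1\geq(1-t)\sum_k\chi(\Delta_k)t^k=V-\frac t2T=V\cdot\frac{1-3t+t^2}{1+t+t^2}.\]
The directed graph is vertex transitive, so $N_{k+l}\leq N_kN_l$. This gives $N_k\geq\tau^k$, and so $V(t)\to\infty$ as $t\nearrow1/\tau$. Hence $1/\tau$ is at least $(3-\sqrt5)/2$, the smaller root of $1-3t+t^2$.
\end{proof}

To remove the degeneracy at the vertices, add a small multiple of a Riemannian norm to $F^\Delta_\mu$. This does not increase the entropy, and it changes the area arbitrarily little. We conclude that
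\[\inf_F h(F)^2\Area^{\HT}(F)\leq\frac{18}{\pi}\Big(\log\frac{3+\sqrt5}{2}\Big)^2|\chi(M)|<0.85\cdot2\pi|\chi(M)|,\]
which is the upper bound stated in the introduction. The Busemann area of the same metric is larger by the factor $4\pi^2/27$, so there is no conflict with Theorem \ref{main}. In fact that theorem bounds the entropy from the other side, and we get
\[0.866<h(F^\Delta_\mu)<0.963.\]

\end{document}
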